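\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\capa}{\operatorname{cap}_2}
\newcommand{\area}{\operatorname{area}}

\begin{document}

\title{Capacity vs surface-area: the sharp constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact convex set $\Omega\subset\R^3$ of positive surface-area satisfies
$$
\capa(\Omega)\ge 4\sqrt{\frac2\pi}\,\sqrt{\area(\partial\Omega)}+\frac{\operatorname{vol}(\Omega)}{12\area(\partial\Omega)}.
$$
This is the P\'olya--Szeg\H o conjecture with a volume remainder, and it replaces Xiao's constant $3\sqrt\pi/2$ by the optimal one. We also show that the analogous conjecture in $\R^n$ is false for all large $n$.
\end{abstract}
\maketitle

\section{Overview}

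For a compact set $\Omega\subset\R^n$, $n\ge3$, let
$$
\capa(\Omega)=\inf\Big\{\int_{\R^n}|\nabla f|^2:\ f\in C_c^\infty(\R^n),\ f\ge1\text{ on }\Omega\Big\}.
$$
Both sides of a flat convex set count towards its surface-area. We write $|\cdot|$ for the volume of a solid or the area of a face, $B$ for the unit ball, and $\sigma_{n-1}=\area(\partial B)$. Support functions, area measures, mixed area measures and mixed volumes are denoted by $h_M$, $S_M$, $S_{M,N}$ and $V$. The following known facts will be used.

\begin{itemize}
\item[(a)] Continuity -- capacity, surface-area and volume are continuous along decreasing sequences of compact convex sets.

\item[(b)] Level sets \cite{Lewis} -- the equilibrium potential $u$ of a convex body $K$ has no critical point outside $K$. For $0<t<1$ the set $\{u\ge t\}$ is convex, its boundary is smooth with positive Gauss curvature, and $\capa(K)=\int_{\{u=t\}}|\nabla u|$.

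\item[(c)] Mixed volumes in $\R^3$ \cite[Chapters 5 and 7]{Sch} -- $3V(M,M',N)=\int h_N\,dS_{M,M'}$ is symmetric and monotone, and $V(M,M,N)^3\ge|M|^2|N|$. The mass of $S_{M,N}$ at $\nu$ is the mixed area of the faces of $M$ and $N$ with normal $\nu$, so it is at least the geometric mean of their areas.

\item[(d)] Diskant's inequality \cite[\S7.2]{Sch} -- let $N,P\subset\R^3$ be convex bodies, let $W=V(N,N,P)$, and let $\tau$ be least such that $\tau N$ contains a translate of $P$. Then
$$W^{3/2}-|N||P|^{1/2}\ge\big(W^{1/2}-\tau^{-1}|P|^{1/2}\big)^3.$$

\item[(e)] Coverings \cite{BW} -- for $n\ge4$ and $0<\phi<\pi/2$, the sphere $\partial B$ has a covering by caps of radius $\phi$ with multiplicity at most $400n\log n$.
\end{itemize}

Our starting point is Xiao's lower bound \cite[Theorem 2.1]{X} for the capacity of a convex set in terms of its surface-area. There are two results.

\begin{itemize}
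\item[(f)] Dimension three (\S\ref{s2}) -- Theorem \ref{t1} gives the optimal constant, attained by the disk, together with a remainder. We cut each level set of the potential by planes parallel to the facets of the conductor and compare it with a ball cut in the same way.

\item[(g)] High dimensions (\S\ref{s3}) -- Theorem \ref{t2} gives polytopes with smaller capacity than the flat disk of equal surface-area.
\end{itemize}

\section{Surface-area to capacity in $\R^3$}\label{s2}

P\'olya and Szeg\H o \cite{PS} conjectured that
\begin{equation}\label{conj}
\capa(\Omega)\ge4\sqrt{2/\pi}\,\sqrt{\area(\partial\Omega)}
\end{equation}
for every compact convex $\Omega\subset\R^3$, with equality only for disks. They proved it for planar sets, and for general $\Omega$ with $4/\sqrt\pi=2.256\ldots$ in place of $4\sqrt{2/\pi}=3.191\ldots$. Xiao \cite{X} raised the constant to $3\sqrt\pi/2=2.658\ldots$. Existence of a minimizer, local versions and necessary conditions are treated in \cite{CFG,FGP,BFL,ZZ}, and Jin \cite{Jin} obtained \eqref{conj} when the Gauss curvature is pinched.

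The preprint \cite{LXZZZ} announces a proof of \eqref{conj} by a variational method. We have not verified it, and the later paper \cite{ZZ}, by two of its authors, again presents \eqref{conj} as a conjecture. Nothing from \cite{LXZZZ} is used below.

Our argument builds on two earlier ideas. The truncations generalize the slices in the Schwarz symmetrization that settles the planar case in \cite{PS}. The comparison of area with the growth of volume on each level set is a weighted form of the one in \cite{X}.

\begin{theorem}\label{t1}
If $\Omega\subset\R^3$ is compact and convex with $\area(\partial\Omega)>0$, then
\begin{equation}\label{main}
\capa(\Omega)\ge 4\sqrt{\frac2\pi}\,\sqrt{\area(\partial\Omega)}+\frac{|\Omega|}{12\area(\partial\Omega)}.
\end{equation}
Consequently \eqref{conj} holds, with equality if and only if $\Omega$ is a disk.
\end{theorem}

\begin{proof}
By \eqref{main}, equality in \eqref{conj} forces $\Omega$ to be planar. Among planar sets the disks are the only extremals (\cite{PS}; see \cite{COR} for a quantitative form). So only \eqref{main} needs proof.

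By (a) and scaling, let $\Omega=K$ be a polytope of surface-area $1$ with $0$ in its interior. Its facets have unit normals $\nu_i$ and areas $a_i$, so $\sum a_i=1$ and $\sum a_i\nu_i=0$. Put $z_0=3|K|$.

\medskip
{\it Step 1: truncations.} Let $L$ be a smooth convex body with positive Gauss curvature. For $h=(h_i)$ put
\begin{gather*}
L_h=\{x\in L:\ x\cdot\nu_i\le h_i\ \forall\, i\},\qquad G_i=L_h\cap\{x\cdot\nu_i=h_i\},\qquad r_i=\sqrt{|G_i|/a_i},\\
r(h)=\min_i r_i,\qquad z(h)=\sum a_ih_i,\qquad \Sigma(h)=\area(L_h\cap\partial L).
\end{gather*}
Where $|L_h|>0$, the $|G_i|$ are locally Lipschitz and $\partial|L_h|/\partial h_i=|G_i|$. Each $r_i$ is nondecreasing in $h_j$ for $j\ne i$. By Brunn--Minkowski it is concave where $G_i\neq\emptyset$.

We have $S_{L_h}\ge r(h)^2S_K$ and $3V(K,K,L_h)\le z(h)$, with equality in the latter if $r(h)>0$. So (c) gives, for $L_h\ne\emptyset$,
\begin{equation}\label{mink}
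\frac{r(h)^2z(h)}3\le|L_h|\le\frac{z(h)^3}{3z_0^2},\qquad z(h)\ge z_0r(h).
\end{equation}

Let $N\subset B$ be compact and convex, put $\varphi_i=h_N(\nu_i)$, and suppose its face with normal $\nu_i$ has area at least $\rho^2a_i$ for every $i$. For $h'\le h$, $M=L_h$ and $M'=L_{h'}$,
$$
\int h_N\,(dS_M-dS_{M'})=\int(h_M-h_{M'})\,(dS_{M,N}+dS_{M',N}).
$$
Since $h_N\le1$, the left side is at most $\Sigma(h)-\Sigma(h')+\sum\varphi_i(|G_i|-|G_i'|)$. On the right the integrand is nonnegative, and $S_{M,N}$ has mass at least $a_ir_i\rho$ at $\nu_i$. Passing to Stieltjes sums, we get
\begin{equation}\label{wulff}
d\Sigma+\sum\varphi_i\,d|G_i|\ge2\rho\sum a_ir_i\,dh_i
\end{equation}
along a continuous nondecreasing path in $\{|L_h|>0\}$, where $N$ and $\rho$ may vary continuously. We use two paths.

{\it The upper branch.} Let $R^*=\max r(h)$ and $0<r\le R^*$. The set $\{h:r(h)\ge r\}$ is compact, convex and closed under coordinatewise maxima. So it has a greatest element $h^r$, and $r_i(h^r)=r$ for all $i$. The map $r\mapsto h^r$ is nonincreasing, concave and continuous, and $L_{h^r}\uparrow L$ as $r\downarrow0$. Define
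$$
T(r)=z(h^r)-z_0r,\qquad \mathcal D(r)=|L_{h^r}|-r^2z(h^r)+\tfrac23z_0r^3.
$$
Then $\mathcal D'=-2rT$. By \eqref{mink} and concavity, $T>0$ on $[0,R^*)$.

If $r(h)\ge r$, then $|L_h|-r^2z(h)$ is nondecreasing along the segment from $h$ to $h^r$. Hence
\begin{equation}\label{env}
\begin{aligned}
&\mathcal D_{L'}(r)-\mathcal D_L(r)\ge|L'_{h^r}\setminus L|&&\text{if }L\subset L',\ h^r=h^r_L;\\
&\mathcal D_L(r)\ge\int_r^12sz_0(1-s)\,ds&&\text{if }K\subset L,\ r\le1.
\end{aligned}
\end{equation}

{\it The descent.} Starting from $h^{R^*}$, lower a coordinate with least $r_i$ by a small amount, repeat, and let the step tend to $0$. By Arzel\`a--Ascoli we obtain a monotone Lipschitz path, parametrized by $z$, which ends at a nonempty set of zero volume. On it, $h_i$ is locally constant wherever $r_i>r(h)$. Thus $d|L_h|=r(h)^2dz$. By \eqref{mink}, $r(h)\to0$ at the end.

\medskip
{\it Step 2: truncations of the ball.} For $L=B$ write $\rho^*$ for $R^*$, and put $\zeta_+(\rho)=z(h^\rho)$ and $\zeta^*=\zeta_+(\rho^*)$. The function $\zeta_+$ is concave and decreasing, with $\zeta_+(0)=1$.

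View $r(h)$ along the descent of $B$ as a function of $z\in[0,\zeta^*]$, equal to $0$ below the endpoint. Let $\bar r$ be its least concave majorant, and put
$$
\zeta_-(\rho)=\min\{z:\bar r(z)\ge\rho\},\qquad \zeta=\zeta_+-z_0\rho,\qquad \ell=\zeta_--z_0\rho .
$$
By \eqref{mink}, $\ell$ is convex and nonnegative with $\ell(0)=0$. So $\ell$ is nondecreasing, and clearly $\ell\le\zeta$.

Let $\varphi(\rho)$ be the descent vector at the contact points of the majorant. Let $\varphi_i(0)=x_0\cdot\nu_i$, where $x_0$ lies in the final set, and interpolate linearly in between. Then $\varphi$ is continuous and nondecreasing, $z(\varphi(\rho))=\zeta_-(\rho)$, and $r(\varphi(\rho))\ge\rho$ by concavity. Since the two paths together sweep out $B$,
\begin{equation}\label{vol}
v:=\int_0^{\rho^*}2\rho(\zeta-\ell)\,d\rho\ge\frac{4\pi}3.
\end{equation}
We need one further property of each profile.

\smallskip
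{\it Claim 1.} $\int_0^{\rho^*}\rho\,\ell\ge\frac34\rho^*\int_0^{\rho^*}\ell$.

We first show, for convex bodies $P$ and $N$, that
\begin{equation}\label{rev}
S_P\le S_N\quad\Longrightarrow\quad 3V(P,P,N)\le2|N|+|P|.
\end{equation}
Normalize $|N|=1$, take $W,\tau$ as in (d), and put $\sigma=3-3V(P,P,N)$. We must show $|P|\ge1-\sigma$. Integrating $h_P$ and $h_N$ against the centred measure $S_N-S_P$ gives
$$0\le3W-3|P|\le\tau\sigma.$$
If $\tau\le1$, then $W\ge V(P,P,N)$, and so $|P|\ge1-2\sigma/3$. If $\tau>1$, expanding (d) and using $W\ge|P|$ gives $3W\ge\tau+|P|(3\tau^{-1}-\tau^{-2})$. Hence
$$\tau(1-\sigma)\le|P|(3-3\tau^{-1}+\tau^{-2})\le\tau|P|.$$
This proves \eqref{rev}.

At a contact point apply \eqref{rev} to $P=\rho K$ and $N=B_{\varphi(\rho)}$. Since $|N|\le\rho^2\zeta_-(\rho)-\int_0^\rho2s\zeta_-\,ds$, we get
$$
4\Gamma(\rho)\le\rho^2\ell(\rho),\qquad\text{where }\ \Gamma(\rho)=\int_0^\rho s\ell\,ds .
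$$
Between contact points $\ell$ is affine. There $(4\Gamma-\rho^2\ell)'=\rho(2\ell-\rho\ell')$ can change sign only from $-$ to $+$, so the inequality persists. Therefore
$$\int\ell=\frac{\Gamma(\rho^*)}{\rho^*}+\int\frac\Gamma{\rho^2}\le\frac{\Gamma(\rho^*)}{\rho^*}+\frac14\int\ell,$$
which is Claim 1.

\smallskip
{\it Claim 2.} For some $\eta\in[\zeta^*,1)$, the function $E(\rho)=\sqrt{1-(1-\eta^2)(\rho/\rho^*)^2}$ satisfies $\int_0^\varrho\rho(\zeta_+-E)\,d\rho\ge0$ for all $\varrho\le\rho^*$, with equality at $\varrho=\rho^*$.

Let $0<\rho<\rho^*$, $h=h^\rho$, $N=B_h$ and $s=\zeta_+(\rho)$. The spherical part of $\partial N$ has positive area, since otherwise $N$ is a translate of $\rho K$ and $T(\rho)=0$. Its centroid is $0$. Hence all $h_i>0$.

On $G_i$ consider the tangent field
$$
f_i(x)(x-h_i\nu_i),\qquad f_i=\frac1{|x|(|x|+h_i)}-\frac1{1+h_i}.
$$
It vanishes on $\partial B$ and has divergence $h_i|x|^{-3}-2/(1+h_i)$. On an edge $G_i\cap G_j$ with $\nu_i\cdot\nu_j=\cos\theta$, the two outward flux densities add up to
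$$
\frac{(f_i-f_j)(h_j-h_i)+(1-\cos\theta)(f_ih_i+f_jh_j)}{\sin\theta}\ge0,
$$
because $f_i$ is nonnegative and nonincreasing in $h_i$ for $|x|\le1$. Counting solid angles and using Jensen's inequality,
$$
4\pi-\Sigma(h)=\sum\int_{G_i}\frac{h_i}{|x|^3}\ge\sum\frac{2\rho^2a_i}{1+h_i}\ge\frac{2\rho^2}{1+s}.
$$

Let $a(s)$ be the squared length of $\{\zeta_+>s\}$, and let $U(s)=\int_s^1a$. For $s\ge\zeta^*$ we have $a(s)=\rho^2$ and $U(s)=|B\setminus N|$. Since $3|N|=\Sigma(h)+s\rho^2$, we obtain
$$
U(s)\ge a(s)\,\frac{(1-s)(2+s)}{3(1+s)}\qquad(s\ge\zeta^*).
$$
Define $a_\eta,U_\eta$ in the same way from $E$. They give equality here for $s\ge\eta$, so $U/U_\eta$ is nondecreasing on $[\eta,1)$. Also $U_{\zeta^*}(0)\le U(0)<(\rho^*)^2$, so we can choose $\eta$ with $U_\eta(0)=U(0)$.

On $[0,\eta]$ we have $a\le a_\eta$, hence $U\ge U_\eta$. By monotonicity, $U\ge U_\eta$ on $[0,1]$. Thus $a$ is majorized by $a_\eta$, and $\int\min(a,\varrho^2)\ge\int\min(a_\eta,\varrho^2)$. This is Claim 2.

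\smallskip
Define $A$, $\rho_1$ and $\Delta$ by
$$
A=\int_0^{\rho^*}(\zeta-\ell)=\int_0^{\rho_1}\zeta,\qquad
\Delta=\int_{\rho_1}^{\rho^*}\rho\,\zeta-\int_0^{\rho^*}\rho\,\ell .
$$
The function $\zeta1_{\rho>\rho_1}-\ell$ has mean zero and changes sign from $-$ to $+$, so $\Delta\ge0$. Since $\zeta$ decreases, Claim 1 gives $\Delta\le\frac14(2\rho_1-\rho^*)\int_{\rho_1}^{\rho^*}\zeta$. Put $\lambda=\min(\rho^*,1.1\rho_1)$. Using $(\rho^*-\rho_1)(2\rho_1-\rho^*)\le\rho_1^2/4$, we conclude that
\begin{equation}\label{delta}
\rho^*\le2\rho_1,\qquad \Delta\le\frac{\rho_1^2\zeta(\rho_1)}{16},\qquad\int_{\rho_1}^\lambda\rho\,\zeta\ge1.6\Delta .
\end{equation}

\medskip
{\it Step 3: an isoperimetric inequality for truncations.} Now let $L\supset K$. For $0\le\underline r<R^*$ let $\tilde\rho(r)=\alpha(r-\underline r^2/r)$, with $\alpha$ chosen so that $\tilde\rho(R^*)=\rho^*$. Extend $\tilde\rho$ by constants outside $[\underline r,R^*]$, and put
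$$
\mathcal G(h)=\Sigma(h)+\sum a_i\int_0^{r_i}2s\,\varphi_i(\tilde\rho(s))\,ds .
$$
Follow the descent of $L$ in the direction of increasing $z$, and write $r=r(h)\le R^*$. A face with $r_i>r$ does not move. For it, $d|G_i|\ge0$ and $\varphi_i(\tilde\rho(r_i))\ge\varphi_i(\tilde\rho(r))$. So \eqref{wulff} with $N=B_{\varphi(\tilde\rho(r))}$ gives
$$
d\mathcal G\ge2r\tilde\rho(r)\,dz\ge2\alpha\,d\big(|L_h|-\underline r^2z\big).
$$
Integrate from $z=z_0\underline r$, or from the end of the descent if that is higher. At this point $|L_h|-\underline r^2z\le-\frac23z_0\underline r^3$ by \eqref{mink}. Moreover
$$\mathcal G\ge\Sigma+\sum(x_0\cdot\nu_i)|G_i|=\int_{L_h\cap\partial L}(1-x_0\cdot\nu)\ge0.$$
After rearranging, the result is
\begin{equation}\label{peak}
\Sigma(h^{R^*})\ge2\alpha\mathcal D(R^*)+2R^*\rho^*T(R^*)-\int_{\underline r}^{R^*}2r\,\ell(\tilde\rho)\,dr .
\end{equation}
Letting $\underline r\uparrow R^*$ shows that $\mathcal D(R^*)\le0$. By \eqref{env}, $\mathcal D$ has a unique zero $R\in[1,R^*]$. The number $R$ is monotone in $L$ and homogeneous of degree one.

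On the upper branch of $L$, use \eqref{wulff} with $N$ on the upper branch of $B$. For any continuous $\rho(r)\in[0,\rho^*]$ it gives
\begin{equation}\label{upper}
-d\Sigma(h^r)\ge2r\big(\zeta(\rho)\,dr-\rho\,dT\big).
\end{equation}
Take $\underline r<R$ and put $\varrho=\tilde\rho(R)$. Integrate \eqref{upper} over $[R,R^*]$ with $\rho=\tilde\rho$, and add \eqref{peak}. Since $(r\tilde\rho)'=2\alpha r$ and $\mathcal D(R)=0$,
$$
\Sigma(h^R)\ge2R\varrho T(R)+2R^2\int_0^{\rho^*}(\zeta1_{\rho>\varrho}-\ell)\,k\,d\rho,\qquad k(\tilde\rho(r))=\frac r{R^2\tilde\rho'(r)} .
$$

The function $k$ is convex, being a positive multiple of $\rho+(\rho^2+2d^2)/\sqrt{\rho^2+4d^2}$ with $d=\alpha\underline r$. Put $g=(R^2-\underline r^2)/(R^2+\underline r^2)$. Then $k(\varrho)=g/\varrho$ and $\int_0^\varrho k=g/(1+g)$. Let $\bar k$ be the affine function with these two properties.

By convexity, $k-\bar k$ changes sign from $+$ to $-$ on $[0,\varrho]$ and is nonnegative afterwards. Since $\ell$ is nondecreasing and $\ell\le\zeta$, we may replace $k$ by $\bar k$. Therefore
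\begin{equation}\label{core}
\begin{gathered}
\Sigma(h^R)\ge2R\varrho T(R)+2R^2\mathcal X,\\
\varrho^2\mathcal X=\frac g{1+g}\int_0^{\rho^*}(\zeta1_{\rho>\varrho}-\ell)\big((1-g)\varrho+2g\rho\big)\,d\rho .
\end{gathered}
\end{equation}
This holds whenever $0<g\le1$ and
\begin{equation}\label{adm}
\frac{\rho^*}\varrho=\frac{\gamma+\gamma^{-1}}2+\frac{\gamma-\gamma^{-1}}{2g},\qquad\gamma=\frac{R^*}R .
\end{equation}
If $R=R^*$, letting $g\downarrow0$ shows that \eqref{core} also holds for $g=0$ and any $\varrho\le\rho^*$.

\medskip
{\it Step 4: the weight.} Approximate $\zeta1_{[0,\rho_1]}$ from below by a nonincreasing function $\xi$ that is concave on its support, of the form
$$
\xi=c_0(1-\rho/p_0)_+-\sum_{j=1}^Jc_j(1-\rho/p_j)_+,
$$
where $c_j\ge0$, $p_j<p_0\le\rho_1$ and $\xi(0)=1$. Put
$$
A'=\int\xi,\quad v_2=\int2\rho\xi,\quad v_4=\int4\rho^3\xi,\quad\kappa=\frac\pi{4A'},\quad\epsilon=\frac{2\Delta}{3v_2}.
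$$
By \eqref{delta} we may assume $\epsilon\le1/23$. H\"older's inequality for the probability measure $-d\xi$ gives $v_2^3\le A'^2v_4$. Chebyshev's inequality gives $v_2\le\rho_1A'$.

Since $\sum_{j\ge1} c_jp_j^2<c_0p_0^2$, the equation
$$
c_0p_0^2w(p_0x)-\sum_{j\ge1}c_jp_j^2w(p_jx)=\frac{2\kappa^2}{(\kappa^2+x^2)^2}
$$
is solved by a Neumann series. The solution $w$ is smooth, positive and decreasing, and it is a positive combination of functions $(1+\tau y^2)^{-2}$. The equation says, after two integrations, that
\begin{equation}\label{dec}
F_0(x):=x^3\int\xi(\rho)\,\rho\,w(x\rho)\,d\rho=x-\kappa\arctan(x/\kappa).
\end{equation}
Divide \eqref{dec} by $x$ and let $x\to\infty$. Also integrate \eqref{dec} against $x^{-3}$ and against $x^{-5/2}$, noting that $\int\xi\rho^{-1/2}\le2\sqrt{A'}$. This gives
$$
\int_0^\infty yw=1,\qquad\int_0^\infty w=1,\qquad\int_0^\infty\sqrt y\,w\ge\frac{\sqrt{2\pi}}3 .
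$$
Let $Y:[0,1)\to[0,\infty)$ be the inverse of $y\mapsto\int_0^yw$. It is convex. By H\"older's inequality,
\begin{equation}\label{theta}
\int_0^1Y^2\,\frac{1-s}s\,ds\ge\Big(\int_0^1\sqrt Y\Big)^4\Big(\int_0^1\Big(\frac s{1-s}\Big)^{1/3}ds\Big)^{-3}\ge\frac{\sqrt3}{2\pi}.
\end{equation}

Taylor expansion of \eqref{dec} gives $w(y)=w(0)(1-2\beta y^2+\cdots)$, with
$$w(0)=\frac2{3v_2\kappa^2},\qquad\beta=\frac{3v_2}{5v_4\kappa^2}.$$
Put $\bar w(y)=y^{-1}\int_0^yw$. For one function $(1+\tau y^2)^{-2}$ this average is at most $(1+\tau y^2)^{-1/2}$. So Jensen's inequality yields $w\ge w(0)(1+\beta y^2)^{-2}$ and $\bar w\le w(0)^{3/4}w^{1/4}$. Hence
\begin{equation}\label{wb}
w\ge w(0)(1+\beta y^2)^{-2},\qquad1\le\bar w/w\le(1+\beta y^2)^{3/2}.
\end{equation}

Finally, define
$$
b=0.53\Big(\frac{\rho_1A'}{v_2}\Big)^2\ge0.53,\qquad F(x)=F_0(x)+\frac{\Delta w(0)\,x^3}{(1+bx^2/\kappa^2)^4}.
$$
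Note that $b/\kappa^2\ge0.73(1.1\rho_1)^2\beta$.

\medskip
{\it Step 5: choice of the parameters.} Given $L$ and $y>0$, we choose $(\varrho,g)$ satisfying \eqref{core} such that, with $x=y/\varrho$,
\begin{equation}\label{point}
\widehat F:=x^3\Big(\int_0^\varrho\zeta(\rho)\,\rho\,w(x\rho)\,d\rho+\varrho^2\bar w(y)\mathcal X\Big)\ge F(x).
\end{equation}
Below, $w$ and $\bar w$ are evaluated at $y$. Let
$$\chi(g)=\frac{2g^2}{1+g},\qquad\psi(g)=1.1g-0.1\chi(g).$$
On $[0,1]$ we have $\chi'\le1.5$ and $\psi'\ge0.95$, and $\psi(1)=1$. Define $g_*$ by $\psi(g_*)=w/\bar w$. Consider the broken line
$$
(0,1)\to(\rho_1,1)\to(\rho_1,g_*)\to(\lambda,g_*)\to(\lambda,0)
$$
in the $(\varrho,g)$-plane. If $R<R^*$, exactly one of its points satisfies \eqref{adm}, and we choose that point. If $R=R^*$, we choose $(\lambda,0)$. The choice is continuous in $y$.

On the first segment, $\varrho^2\mathcal X=\Delta+\int_\varrho^{\rho_1}\rho\zeta$. Since $w$ decreases, $\widehat F-F_0\ge x^3\bar w\Delta$.

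On the other segments put $D=\int_{\rho_1}^\varrho\rho\zeta$. Since $\varrho\int_{\rho_1}^\varrho\zeta\le1.1D$, we have $\varrho^2\mathcal X\ge\chi(g)\Delta-\psi(g)D$. Thus
$$
\widehat F-F_0\ge x^3\bar w\big[\chi(g)\Delta+(\psi(g_*)-\psi(g))D\big].
$$
On the second segment $D=0$ and $g\ge g_*$. On the third, $g=g_*$. On the fourth, $D\ge1.6\Delta$ by \eqref{delta}, and $\chi'\le1.6\psi'$. So in every case
$$
\widehat F-F_0\ge x^3\bar w\chi(g_*)\Delta=\frac{x^3w\Delta}{1+0.55e},\qquad e=\frac1{g_*}-1.
$$
Here $\bar w/w-1=e(1.9+e)/(2+1.1e)\ge e/1.1$. With $t=\beta y^2$, comparison of coefficients gives
$$
(1+t)^2\Big(1+0.605\big(\tfrac32t+\tfrac38t^2\big)\Big)\le(1+0.73t)^4 .
$$
Together with \eqref{wb} and $y\le1.1\rho_1x$, this proves \eqref{point}.

\medskip
{\it Step 6: integration over the level sets.} Let $u$ be the equilibrium potential of $K$. Apply the above to $L=L(t)=\{u\ge t\}$ for $t\in[t_0,1-t_0]$. By (b), $L(t')\supset e^{c(t-t')}L(t)$ for $t'<t$ and some $c>0$. So $e^{ct}R(t)$ is nonincreasing.

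Fix $\mu>0$, and take a Carath\'eodory solution of
$$
\frac{\dot m}m=\frac2{\mu x},\qquad x=\frac y\varrho,\qquad y=Y\big(R(t)m\big),\qquad m(t_0)=m_0,
$$
where $m_0>0$ is small and $\varrho$ is chosen by Step 5. When $Rm$ is near $1$ we have $\dot m/m<c$. So the solution exists on the whole interval with $Rm<1$, and in particular $m<1$.

For $0\le r\le R$ put
$$\phi(r,t)=\frac{\mu Y(rm)}r,\qquad\rho(r,t)=\frac{Y(rm)}x\le\varrho.$$
Then $\phi$ increases with $r$, and $2\partial_r(r\phi\rho)=r\,\partial_t\phi^2$. Define
\begin{gather*}
\Phi=\phi(0)+\int_0^R1_{L_{h^r}}\,d\phi(r)\quad\text{on }\partial L,\\
\mathcal F(t)=\phi(0)^2\mathcal D(0)+\int_0^R\mathcal D\,d\phi^2=\int_0^R2rT\phi^2\,dr .
\end{gather*}
The sets $L_{h^r}$ are nested, so $\Phi^2=\phi(0)^2+\int_0^R1_{L_{h^r}}\,d\phi^2$. Extend $\mathcal D$ by $0$ for $r>R$; it is then nonincreasing in $t$. By \eqref{env} and the co-area formula, as measures in $t$,
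$$
d\mathcal F\le\Big(\int_0^R2rT\,\partial_t\phi^2\,dr-\int_{\partial L}\frac{\Phi^2}{|\nabla u|}\Big)dt .
$$
On the other hand, $\int_{\partial L}\Phi=\phi(R)\Sigma(h^R)-\int_0^R\phi\,d\Sigma$. Using \eqref{upper}, \eqref{core} and an integration by parts, we get
$$
2\int_{\partial L}\Phi\ge\frac{4\mu}{mx}\widehat F+\int_0^R2rT\,\partial_t\phi^2\,dr .
$$
Let $F^*(m)=\sup_{x\ge0}(mx-F(x))$. Since $|\nabla u|\ge2\Phi-\Phi^2/|\nabla u|$, (b) and \eqref{point} give
\begin{equation}\label{diff}
\capa(K)\,dt\ge4\mu\,dt-2\mu^2F^*(m)\frac{dm}{m^2}+d\mathcal F .
\end{equation}

We have $\mathcal F(t_0)\to0$ as $m_0\to0$. Put $m_1=m(1-t_0)$ and $\Theta(m)=z_0\int_0^mY^2$. The second line of \eqref{env} gives
$$
\mathcal F(1-t_0)\ge\int_0^12rz_0(1-r)\phi^2\,dr=2\mu^2\int_0^{m_1}\Theta(m)\frac{dm}{m^2}.
$$

Next we check that $\Theta\le F^*$ on $(0,1)$. By \eqref{wb} and \eqref{delta},
$$F(x)-F_0(x)\le\Delta x^3w(1.1\rho_1x)\le x^3\int_{\rho_1}^\lambda\zeta\rho\,w(x\rho)\,d\rho.$$
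Also $\zeta\le1-z_0\rho$, and $\int_0^mY\le m$ because $Y$ increases and $\int_0^1Y=1$. So at $x=Y(m)/\lambda$,
$$F(x)\le\int_0^m(x-z_0Y)Y\,ds\le mx-\Theta(m).$$

Now integrate \eqref{diff}, let $m_0\to0$ and then $t_0\to0$, and optimize in $\mu$. With \eqref{theta} we obtain
$$
\frac2{\capa(K)}\le\int_0^1(F^*-\Theta)\frac{dm}{m^2}\le\int_0^1F^*\frac{dm}{m^2}-\frac{\sqrt3}{2\pi}z_0 .
$$

It remains to estimate the last integral. With $s=x/\kappa$,
$$
F'=\frac{s^2}{1+s^2}\big(1+\epsilon H(s)\big),\qquad H=\frac{(1+s^2)(3-5bs^2)}{(1+bs^2)^5}.
$$
Since $b\ge1/2$, we have $H\ge-1$ and
$$
\int_0^\infty\frac{H\,ds}{1+s^2}=\frac{5\pi}{16\sqrt b},\qquad
\sqrt b\int_0^\infty H^2\le\int_0^\infty\frac{(1+2s^2)^2(3-5s^2)^2}{(1+s^2)^{10}}\,ds=\frac{841\pi}{1024}.
$$
We use $F^*(m)\le\int_0^\infty(m-F')_+\,dx$, and $\epsilon H-\log(1+\epsilon H)\le\epsilon^2H^2/(2-2\epsilon)$. As $\epsilon\le1/23$,
\begin{align*}
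\int_0^1F^*\frac{dm}{m^2}&\le\int_0^\infty(F'-1-\log F')\,dx
\le\frac{\pi\kappa}2\Big(1-0.94\cdot\frac{5\epsilon}{8\sqrt b}\Big)\\
&\le\frac{\pi^2}{8A'}\Big(1-\frac{0.53\Delta}{\rho_1A'}\Big).
\end{align*}
Letting $A'\to A$, we arrive at
\begin{equation}\label{key}
\frac2{\capa(K)}\le\frac{\pi^2}{8(A+0.53\Delta/\rho_1)}-\frac{\sqrt3}{2\pi}z_0 .
\end{equation}

\medskip
{\it Step 7: the final inequality.} We shall prove that
\begin{equation}\label{goal}
A+\frac{0.53\Delta}{\rho_1}\ge\frac{\pi^2}8\Big(\frac\pi{\sqrt{6v}}+0.27z_0\Big)^{-1}.
\end{equation}
Given this, \eqref{key} and \eqref{vol} yield $2/\capa(K)\le\sqrt{\pi/8}-0.0056z_0$. Hence
$$\capa(K)\ge4\sqrt{2/\pi}+\tfrac{16}\pi\cdot0.0056z_0\ge4\sqrt{2/\pi}+|K|/12,$$
which is \eqref{main}.

For $q\in\{1,\frac43\}$ put
$$
I_q(\varrho)=\frac{qv}{2\varrho}+\int_0^\varrho\Big(1-\frac{q\rho}\varrho\Big)(E-z_0\rho)\,d\rho .
$$
If $E$ is replaced by $\zeta_+$, then $I_1(\rho_1)$ becomes $A+\Delta/\rho_1$, and by Claim 1 $I_{4/3}(\rho^*)$ becomes a lower bound for $A$. The function $1/\rho-q/\varrho$ decreases in $\rho$. So Claim 2 and an integration by parts give
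$$A+\Delta/\rho_1\ge I_1(\rho_1),\qquad A\ge I_{4/3}(\rho^*).$$
Claim 2 also shows that $E\ge z_0\rho$ on $[0,\rho^*]$ and
\begin{equation}\label{sand}
\int_0^{\rho_1}2\rho(E-z_0\rho)\le v\le\int_0^{\rho^*}2\rho(E-z_0\rho).
\end{equation}

Inequality \eqref{goal} is invariant under rescaling $\rho$, with $z_0\rho$ kept fixed. So assume $E=\sqrt{1-\rho^2}$, and write $\frac32v=1-c$ with $c=\cos\vartheta$, $0<\vartheta\le\pi/2$. The integral $\int_0^\varrho2\rho(E-\rho\cot\vartheta)$ attains its maximum $v$ at $\varrho=\sin\vartheta$. By \eqref{sand} and \eqref{delta},
$$z_0\le\cot\vartheta,\qquad\rho_1\le\sin\vartheta,\qquad\rho^*\le2\sin\vartheta.$$
It suffices to show that
$$
0.47I_{4/3}(\rho^*)+0.53I_1(\rho_1)\ge\frac{\pi^2}8\Big(\frac\pi{2\sqrt{1-c}}+0.27z_0\Big)^{-1}.
$$
For fixed $c,\rho_1,\rho^*$, the left side is affine in $z_0$ and the right side is convex. So only the two endpoints need checking.

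\smallskip
{\it Case 1: $z_0=\cot\vartheta$.} Here
$$
I_q(\varrho)-\frac\vartheta2=\int_\varrho^{\sin\vartheta}(E-z_0\rho)\Big(\frac{q\rho}\varrho-1\Big)d\rho .
$$
This is nonnegative if $\varrho\le\sin\vartheta$. It is also nonnegative if $q=\frac43$ and $\sin\vartheta<\varrho\le2\sin\vartheta$, by Chebyshev's inequality. So the left side is at least $\vartheta/2$. With $s=\vartheta/2$, it remains to show
$$
\frac{\pi^2}8\,\Xi(s)\cos s\le0.27,\qquad\Xi(s)=\frac{s^{-1}\sin s-2\sqrt2/\pi}{\frac12-\sin^2s},\qquad0<s<\frac\pi4 .
$$
The function $\Xi$ increases, because the ratio of derivatives $(\tan s-s)/(2s^2\sin s)$ does. We have $\Xi(\pi/6)<0.2185$ and $\Xi(\pi/4-)\cos(\pi/6)<0.2132$. Since $0.2185\,\pi^2/8<0.27$, this case is done.

\smallskip
{\it Case 2: $z_0=0$.} Differentiation shows that $I_q$ attains its minimum on $(0,1]$ at $\varrho=\sqrt{1-s^2}$. Here $c=s^3$ if $q=1$, and $c=(3s+s^3)/4$ if $q=\frac43$. Put $\alpha_q(c)=\frac4\pi\min I_q$. Then $\alpha_q(0)=1$, $\alpha_q(1-)=0$ and
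$$
\alpha_q'(c)=-\frac{4q}{3\pi}\,\frac{P_q(c)}{\sqrt{1-c}},\qquad P_1^2=1+\frac{s^2}{1+s},\qquad P_{4/3}^2=\frac s4+\frac1{1+s},
$$
each with its own $s$. The function $P_1$ increases, and $P_{4/3}$ decreases to $\sqrt3/2$. We must show that
$$f(c):=0.47\alpha_{4/3}+0.53\alpha_1-\sqrt{1-c}\ge0.$$

We have $f(0)=0$ and $\sqrt{1-c}\,f'\ge0.5-0.266P_{4/3}-0.225P_1$. The following entries are upper bounds.
$$
\begin{array}{c|ccccccc}
c&0&0.033&0.069&0.11&0.17&0.25&0.36\\ \hline
P_{4/3}&1&0.9844&0.9690&0.9536&0.9346&0.9149&\\
P_1&&1.0383&1.0580&1.0749&1.0943&1.1152&1.1383
\end{array}
$$
On each interval take $P_{4/3}$ at the left end and $P_1$ at the right end. This shows $f'>0$ on $[0,0.36]$.

For $c\ge0.36$, integrate $\alpha_q'$ from $c$ to $1$. We find that $\alpha_{4/3}/\sqrt{1-c}\ge16\sqrt3/(9\pi)>0.98$, and that $\alpha_1/\sqrt{1-c}$ increases. As $\alpha_1=\frac2\pi(\arccos s+s\sqrt{1-s^2})$, the latter ratio exceeds $1.018$ at $c=0.36$. Finally, $0.47\cdot0.98+0.53\cdot1.018>1$. This proves \eqref{goal}, and with it the theorem.
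\end{proof}

\begin{remark}
{\rm The leading constant in \eqref{main} is optimal, but we make no such claim for $1/12$. Near the ball, the volume-dependent inequality in \cite[Theorem 2.1]{X} remains stronger. That theorem covers all $1<p<n$, whereas Theorem \ref{t1} concerns only $(n,p)=(3,2)$.}
\end{remark}

\section{Surface-area to capacity in high dimensions}\label{s3}

It is natural to ask whether the flat disk stays extremal in $\R^n$. With the normalization of \cite{X}, put
$$
Q(\Omega)=\frac{\capa(\Omega)}{(n-2)\sigma_{n-1}}\Big(\frac{\area(\partial\Omega)}{\sigma_{n-1}}\Big)^{-\frac{n-2}{n-1}},
$$
so that $Q(B)=1$. The answer is negative. Our examples are polytopes circumscribed about a ball, in the spirit of Nazarov's examples for the Gaussian perimeter \cite{Naz}.

\begin{theorem}\label{t2}
For all large $n$ there is a polytope $P\subset\R^n$ with $Q(P)<Q(D)$, where $D$ is the $(n-1)$-dimensional unit disk.
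\end{theorem}

\begin{proof}
In oblate spheroidal coordinates the potential of $D$ is a multiple of $\int_\xi^\infty(1+s^2)^{-(n-1)/2}ds$. Hence
$$
\frac{\capa(D)}{(n-2)\sigma_{n-1}}=\frac{\Gamma(\frac{n-1}2)}{\sqrt\pi\,\Gamma(\frac n2)},\qquad
\frac{\area(\partial D)}{\sigma_{n-1}}=\frac{2\Gamma(\frac n2)}{(n-1)\sqrt\pi\,\Gamma(\frac{n-1}2)} .
$$
So $Q(D)=1+O(n^{-1}\log n)$.

Let $\phi=n^{-1/3}$, and let $\xi_i$ be the centres of a covering as in (e). Put
$$P=\{x:\ x\cdot\xi_i\le\cos\phi\ \forall\,i\}.$$
Its radial function $\varrho$ satisfies $\cos\phi\le\varrho\le1$ and $|\nabla\log\varrho|\le\tan\phi$. Writing $\mathbb E$ for the average over $\partial B$, we have $\area(\partial P)=\sigma_{n-1}\mathbb E\varrho^n/\cos\phi$.

Let $X=-n\log\varrho$. The set $\{X>s\}$ lies in the union of the concentric caps of radius $\phi'$, where $\cos\phi'=e^{s/n}\cos\phi$. So its normalized measure is at most
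$$
400n\log n\,\Big(\frac{\sin\phi'}{\sin\phi}\Big)^{n-1}\le400n\log n\,\exp\Big(-\frac{n-1}n\,s\cot^2\phi\Big).
$$
With $\eta=\phi^2\log n$, it follows that $\mathbb EX=O(\eta)$ and $\mathbb E(e^X-1)^2=O(\eta^2)$.

Put $f=\varrho^{2-n}$ and $\lambda=1/\mathbb Ef$. Outside $P$ define
$$
u_0=\lambda|x|^{2-n},\qquad u_1=(1-\lambda f)(\varrho/|x|)^{n/\phi}.
$$
Then $u_0+u_1=1$ on $\partial P$. Outside $P$ we have $\int|\nabla u_0|^2=\lambda(n-2)\sigma_{n-1}$. By Green's formula, $\int\nabla u_0\cdot\nabla u_1$ is a multiple of $\mathbb E(1-\lambda f)=0$. Moreover,
$$
|\nabla u_1|\le C\Big(\frac n\phi|1-\lambda f|+n\phi f\Big)\frac{(\varrho/|x|)^{n/\phi}}{|x|},
$$
so that $\int|\nabla u_1|^2=n\sigma_{n-1}O(\eta^2/\phi+\phi^3)$.

By Jensen's inequality, $\lambda\le(\mathbb E\varrho^n)^{(n-2)/n}$. Therefore
$$
Q(P)\le(\cos\phi)^{\frac{n-2}{n-1}}+O\Big(\frac{\log^2n}n\Big)=1-\frac12n^{-2/3}+O\Big(\frac{\log^2n}n\Big).
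$$
This is less than $Q(D)$ when $n$ is large.
\end{proof}

\end{document}
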